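\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ha}{\mathcal{H}^2}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Wi}{\mathcal{W}}
\newcommand{\Di}{\mathcal{D}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\step}[2]{\textsc{\underline{Step #1}: #2.}}

\title{Convergence of the phase-field Willmore flow through singularities}
\author{Claude}
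\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in three dimensions, the gradient flow of the phase-field Willmore energy of Bellettini and Paolini converges along subsequences to the Willmore flow for all times, whenever the initial diffuse area is bounded and the initial energy is below the Li--Yau threshold. The data need not be well prepared, and no smooth solution of the limit problem is assumed to exist. At almost every time the limit is a closed embedded surface of class $W^{4,2}$, possibly empty. The proof rests on a regularity theorem for phase fields whose Willmore energy has bounded first variation. It holds at any energy, wherever the limit has density less than two, and this bound on the density is optimal. In particular, in that region the limits of critical points are smooth Willmore surfaces.
\end{abstract}

\maketitle

\section{Introduction}

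The Willmore energy of a surface $\Sigma\subset\R^3$ is
\[
\Wi(\Sigma)=\int_\Sigma H^2\,d\Ha,
\]
where $H$ is the sum of the principal curvatures, so that round spheres have energy $16\pi$. The Willmore flow is the gradient flow of $\frac12\Wi$. It moves a closed surface with outer normal velocity
\begin{equation}\label{eq:V}
V=\Delta_\Sigma H+|A|^2H-\tfrac12H^3,
\end{equation}
where $A$ is the second fundamental form. Smooth solutions exist for a short time \cite{Sim01,KS02}, and for all times if the initial surface is a sphere with energy at most $32\pi$ \cite{KS04}. In higher genus the same energy bound does not prevent curvature from concentrating, since a very small handle costs less than $16\pi$.

Phase fields describe surfaces without prescribing their topology. Let $W(u)=\frac14(1-u^2)^2$ and $\sigma=\int_{-1}^1\sqrt{2W}$. For $\e>0$ and $\Omega\subset\R^3$ open, consider
\[
\En_\e(u,\Omega)=\int_\Omega\Big(\frac\e2|\nabla u|^2+\frac{W(u)}\e\Big)dx,\qquad
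\Wi_\e(u,\Omega)=\frac1\e\int_\Omega f_\e^2\,dx,\qquad f_\e=-\e\Delta u+\frac{W'(u)}\e .
\]
The Allen--Cahn energy $\En_\e$ Gamma-converges to $\sigma$ times the perimeter \cite{MM77}. Following a conjecture of De Giorgi \cite{DG91}, Bellettini and Paolini \cite{BP93} proposed $\Wi_\e$ as an approximation of $\sigma\Wi$ and proved the $\Gamma$-limsup estimate. R\"oger and Sch\"atzle \cite{RS06} proved the matching lower bound at sets of class $C^2$, in dimensions two and three. A nonlocal version of $\Wi_\e$ was introduced by Chan, Freguglia and Inversi \cite{CFI}, see also \cite{CDFIV}.

As explained in \cite{CFI}, such approximations have two purposes: to pass to the limit in minimization problems, and to pass to the limit in gradient flows. Gamma-convergence serves the first one. Here we address the second, for the original functional $\Wi_\e$, which is the one commonly used in computations \cite{DLW04,ERR14,BMO15}. The $L^2$-gradient of $\frac12\Wi_\e$ and the corresponding squared slope are
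\[
g_\e=-\Delta f_\e+\frac{W''(u)}{\e^2}f_\e,\qquad \Di_\e(u,\Omega)=\frac1\e\int_\Omega g_\e^2\,dx,
\]
and the phase-field Willmore flow is the fourth-order equation
\begin{equation}\label{eq:flow}
\e\,\partial_tu_\e=-g_\e\qquad\text{in }\R^3\times(0,\infty).
\end{equation}
Loreti and March \cite{LM00} derived \eqref{eq:V} from \eqref{eq:flow} by formal asymptotics. Fei and Liu \cite{FL21} made this rigorous, in a bounded domain, under two assumptions. A smooth solution of the Willmore flow has to be given, and the initial data have to be $O(\e^{7/2})$-close in $L^2$ to a high-order expansion built from it. They also raised the question of treating \eqref{eq:flow} by energy methods, as was done for the Cahn--Hilliard equation in \cite{Chen96,Le08}.

Our main result makes neither assumption. We write $\chi_E$ for the function equal to $1$ on $E$ and to $-1$ elsewhere, and we set
\[
\mu_\e=\frac1\sigma\Big(\frac\e2|\nabla u_\e|^2+\frac{W(u_\e)}\e\Big)dx,\qquad \alpha_\e=\frac{f_\e^2}\e\,dx.
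\]

\begin{theorem}\label{thm:main}
Let $u_\e$ solve \eqref{eq:flow} with initial data $u^0_\e\in-1+W^{2,2}(\R^3)$ such that
\[
\limsup_{\e\to0}\En_\e(u_\e^0,\R^3)<\infty,\qquad \Lambda:=\frac1\sigma\limsup_{\e\to0}\Wi_\e(u_\e^0,\R^3)<32\pi .
\]
Then every sequence $\e\to0$ has a subsequence along which $u_\e(t)\to\chi_{E_t}$ in $L^1_\loc(\R^3)$ for every $t\ge0$. The sets $E_t$ depend continuously on $t$ in $L^1$ and have the following properties.
\begin{itemize}
\item[(i)] For a.e.\ $t$, the set $E_t$ is bounded and open, $\Sigma_t=\partial E_t$ is either empty or a closed embedded surface of class $W^{4,2}$, and $\mu_\e(t)\wto\Ha\llcorner\Sigma_t$.
\item[(ii)] The surfaces $\Sigma_t$ move by Willmore flow: for every $\varphi\in C^1_c(\R^3)$ and $0\le t_1<t_2$,
\[
\int_{E_{t_2}}\varphi\,dx-\int_{E_{t_1}}\varphi\,dx=\int_{t_1}^{t_2}\!\!\int_{\Sigma_t}\varphi\,\Big(\Delta_{\Sigma_t}H+|A|^2H-\frac12H^3\Big)\,d\Ha\,dt .
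\]
\item[(iii)] For a.e.\ $t$ we have $\displaystyle \Wi(\Sigma_t)+2\int_0^t\!\int_{\Sigma_s}V^2\,d\Ha\,ds\le\Lambda$.
\end{itemize}
\end{theorem}

We add a few comments on the statement.

a) The set $E_0$ need not be smooth, the diffuse energies need not converge to those of $E_0$, and the topology of $\Sigma_t$ is allowed to change. In this respect the theorem is analogous to Ilmanen's result \cite{Ilm93} for mean curvature flow. Here, however, multiplicity one is part of the conclusion, and every term of \eqref{eq:V} is a function in $L^2$. We claim neither uniqueness of the limit nor a rate of convergence, both of which are obtained in \cite{FL21} for the data considered there.

b) The number $32\pi$ is the threshold of Li and Yau \cite{LY82}, equal to $8\pi$ in the normalization $\frac14\int H^2$. We use it only to exclude points of density two or more. For data of arbitrary energy, the limit is regular and moves by Willmore flow wherever its density is less than two (Theorem~\ref{thm:general}). At higher density the situation is different: interfaces are observed to collide and cross \cite{ERR14}.

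c) If the surfaces do not vanish, then suitable rescalings of $\Sigma_t$ converge to a smooth embedded Willmore surface along a sequence of times tending to infinity (Corollary~\ref{cor:long}).

d) We do not treat the nonlocal functional of \cite{CFI}. The identity on which our estimates are based holds for it too, but the compactness theory and the exponential decay that we use are those of the local equation in dimension three.

Following Sandier and Serfaty \cite{SS04}, we reduce Theorem~\ref{thm:main} to a question at a fixed time: what is the limit of $g_\e$ when $\Di_\e$ is bounded? By \cite{RS06}, the limit $\mu$ of $\mu_\e$ is an integral varifold, and its density $\Theta(\mu,\cdot)$ is upper semicontinuous. The answer is our second result.

\begin{theorem}\label{thm:static}
Let $\Omega\subset\R^3$ be open and let $u_\e\in W^{4,2}_\loc(\Omega)$ be a sequence, with $\e\to0$, such that $(\En_\e+\Wi_\e+\Di_\e)(u_\e,\Omega)$ is bounded. Assume, as one may after passing to a subsequence, that $u_\e\to\chi_E$ in $L^1_\loc$, $\mu_\e\wto\mu$ and $\alpha_\e\wto\alpha$. Set
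\[
U=\{x\in\Omega:\Theta(\mu,x)<2\},\qquad M=U\cap\spt\mu .
\]
Then the following hold in the open set $U$.
\begin{itemize}
\item[(i)] $M$ is an embedded surface of class $W^{4,2}_\loc$, it is the boundary of $E$, and $\mu=\Ha\llcorner M$.
\item[(ii)] The measure $\alpha-\sigma H^2\,\Ha\llcorner M$ is a finite sum of Dirac masses, with weights bounded below by a universal constant. Away from these points, $\{u_\e=0\}$ converges to $M$ locally in $C^1$.
\item[(iii)] $\e^{-1}\sqrt{2W(u_\e)}\,g_\e\,dx\wto-\sigma V\,\Ha\llcorner M$, and $\displaystyle\sigma\int_MV^2\,d\Ha\le\liminf_{\e\to0}\Di_\e(u_\e,\Omega)$.
\end{itemize}
In particular, if $\Di_\e(u_\e,\Omega)\to0$, for instance if the $u_\e$ are critical points of $\Wi_\e$, then $M$ is a smooth Willmore surface.
\end{theorem}

The bound on the density cannot be weakened. The saddle solution of \cite{DFP92} gives a sequence with $f_\e\equiv0$ which converges to two crossing planes, and these have density exactly two along their intersection. The convergence of critical points of $\En_\e$ goes back to Hutchinson and Tonegawa \cite{HT00}. For $\Wi_\e$ we know of no earlier general result of this kind. Constrained critical points near Clifford tori were constructed by Rizzi \cite{Riz17}, and uniform convergence of $u_\e$ away from the interface was studied in \cite{DW17}.

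We now describe the proof of Theorem~\ref{thm:static}. In an asymptotic expansion, the singular terms of $g_\e$ cancel only after several orders. We avoid expansions by using translation invariance. For $\e=1$ and $L=-\Delta+W''(u)$, every function $u$ satisfies
\begin{equation}\label{eq:key}
L(\partial_eu)=\partial_ef\qquad\text{for all }e\in\R^3 .
\end{equation}
Near a flat interface we decompose functions along a derivative of $u$ itself. This combines the spectral decomposition of \cite{Chen94,FL21} with the ground state substitution familiar from \cite{AC00}. By \eqref{eq:key}, the errors in the resulting coercivity estimate involve only $f$, and they can be absorbed because the interface is two-dimensional. This gives compactness for the diffuse mean curvature, and Widman's hole-filling argument \cite{Wid71} gives H\"older continuity of the normal. The same identity yields a conservation law, whose limit is the divergence form of the Willmore operator \cite{DD06,Riv08,Ber16}.

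To show that the interface is flat at a scale independent of $\e$, we argue by blow-up, using the theorems of Allard \cite{All72}, R\"oger--Sch\"atzle \cite{RS06} and Wang \cite{Wang17}. This leaves finitely many points where the energy concentrates. We remove them with a three-annulus argument in the style of Simon \cite{Sim83}. As for Willmore surfaces \cite{KS04,Riv08}, the point is that certain residues vanish.

Section~\ref{s:tools} collects the tools. In Section~\ref{s:layers} we study flat transition layers, and in Section~\ref{s:flat} we prove that small energy implies flatness. Theorem~\ref{thm:static} is proved in Section~\ref{s:static} and Theorem~\ref{thm:main} in Section~\ref{s:main}.

\section{Tools}\label{s:tools}

\subsection{Notation}
\begin{itemize}
\item The letters $C,c$ denote positive constants, which are universal unless stated otherwise.
\item We write $x=(y,z)\in\R^2\times\R$. Balls in $\R^3$ and discs in $\R^2$ are $B_r$ and $D_r$, and $Z_r=D_r\times\R$. The gradient in $y$ of a function of $(y,z)$ is $\nabla'$.
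\item The norm and the scalar product of $L^2(\R,dz)$, at fixed $y$, are $\|\cdot\|_z$ and $\langle\cdot,\cdot\rangle_z$.
\item The optimal profile is $q(z)=\tanh(z/\sqrt2)$. It satisfies $q'=\sqrt{2W(q)}$ and $\int_\R q'^2=\sigma$.
\item The inner unit normal of $M=\partial E$ is $N$, and $H=-\dv_MN$. If $E$ lies above the graph of $w$, we set $v=\sqrt{1+|\nabla w|^2}$, so that $H=\dv(\nabla w/v)$.
\item When $\e=1$ we drop the index. Thus $f=-\Delta u+W'(u)$ and $g=Lf$. We also set $\Theta_u(x,r)=\mu_1(B_r(x))/(\pi r^2)$ and $\nu=\nabla u/|\nabla u|$.
\end{itemize}
If $u(x)=u_\e(\e x)$ and $R=\rho/\e$, then
\begin{equation}\label{eq:scaling}
\Theta_u(0,R)=\frac{\mu_\e(B_\rho)}{\pi\rho^2},\qquad\int_{B_R}f^2=\Wi_\e(u_\e,B_\rho),\qquad R^4\int_{B_R}g^2=\rho^4\,\Di_\e(u_\e,B_\rho).
\end{equation}

\subsection{Varifolds and phase fields}
We identify an integral $2$-varifold with its weight measure. The next statement is contained in \cite[Theorems 4.1 and 5.1, Proposition 4.9]{RS06}.

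\begin{theorem}\label{thm:RS}
Let $u_\e\in C^2(\Omega)$, $\Omega\subset\R^3$, with $(\En_\e+\Wi_\e)(u_\e,\Omega)$ bounded, $\mu_\e\wto\mu$ and $\alpha_\e\wto\alpha$. Then $\mu$ is an integral $2$-varifold with generalized mean curvature $\vec H\in L^2(\mu)$, and $\sigma|\vec H|^2\mu\le\alpha$. Moreover $2\e^{-1}W(u_\e)\,dx\wto\sigma\mu$.
\end{theorem}

Let $\mu$ be an integral $2$-varifold with $\vec H\in L^2(\mu)$. We use the following consequences of the monotonicity formula, see \cite{Sim93} and \cite[Appendix A]{KS04}. The density $\Theta(\mu,x)=\lim_{r\to0}\mu(B_r(x))/(\pi r^2)$ exists everywhere, is upper semicontinuous, and is at least $1$ on $\spt\mu$. The blow-ups of $\mu$ at any point subconverge to stationary integral cones. If $\Omega=\R^3$ and $\mu$ is finite, then $\spt\mu$ is compact and
\begin{equation}\label{eq:LY}
\Theta(\mu,x)\le\frac1{16\pi}\int|\vec H|^2\,d\mu\qquad\text{for all }x\in\R^3 .
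\end{equation}

We fix a small $\tau_0>0$, and then a small $\theta_0>0$, such that the following hold.
\begin{itemize}
\item[(A1)] If $\mu$ is stationary and integral in $B_1$ and $\mu(B_1)\le(1+\tau_0)\pi$, then $\mu(\overline B_r(x))\le(1+\tau_0/2)\pi r^2$ whenever $|x|,r\le\theta_0$.
\item[(A2)] If $\mu$ is stationary and integral in $\R^3$ and $\mu(B_r)\le(1+\tau_0)\pi r^2$ for all $r$, then $\mu$ is zero or a plane of multiplicity one.
\item[(A3)] If $u$ is a bounded entire solution of $\Delta u=W'(u)$ and $\Theta_u(0,r)\le1+\tau_0$ for all large $r$, then $u\equiv\pm1$ or $u(x)=q(e\cdot x+c)$ with $|e|=1$ and $c\in\R$.
\end{itemize}
Properties (A1) and (A2) follow from Allard's regularity theorem \cite{All72}. Property (A3) is the rigidity theorem of Wang \cite{Wang17}; recall that bounded entire solutions satisfy $|u|\le1$.

\subsection{Conservation laws}
For $e\in\R^3$, the identity \eqref{eq:key} gives
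\begin{equation}\label{eq:J}
\dv J^\e_e=-g_\e\,\partial_eu,\qquad\text{where}\quad J_e^\e=\partial_eu\,\nabla f_\e-f_\e\nabla\partial_eu-\frac{f_\e^2}{2\e}\,e .
\end{equation}
There is a similar law on a surface $M$ of class $W^{4,2}$. Let $K$ be a Killing field of $\R^3$, with tangential part $K^\top$. Then $\dv_MK^\top=H\,K\cdot N$ and $(\Delta_M+|A|^2)(K\cdot N)=-K^\top\cdot\nabla_M H$. Therefore
\begin{equation}\label{eq:jK}
\dv_M\mathbf j_K=(K\cdot N)V,\qquad\text{where}\quad \mathbf j_K=(K\cdot N)\nabla_MH-H\,\nabla_M(K\cdot N)-\tfrac12H^2K^\top .
\end{equation}
If $M$ is the graph of $w$ and $h=vH$, then $v\,\mathbf j_{e_3}=(j,\,j\cdot\nabla w)$ and $\dv j=V$, where
\begin{equation}\label{eq:j}
j=\frac1v\Big(\nabla h-\frac{\nabla h\cdot\nabla w}{v^2}\nabla w\Big)-\frac{h^2}{2v^3}\nabla w .
\end{equation}

\begin{lemma}\label{lem:boot}
Let $\vartheta\in(0,1)$, $p>2$ and $w\in C^{1,\vartheta}(D_1)\cap W^{2,2}(D_1)$. Assume that $h=vH\in W^{1,p/2}(D_1)\cap L^p(D_1)$ and that $\dv j=F\in L^2(D_1)$ in the sense of distributions. Then $w\in W^{4,2}_\loc(D_1)$, with local bounds depending only on $\vartheta$, $p$ and the norms above, and $V=F$. If $F=0$, then $w$ is smooth.
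\end{lemma}

\begin{proof}
The function $h$ solves a uniformly elliptic equation in divergence form with H\"older coefficients. Its right-hand side is $F+\dv G$ with $|G|\le Ch^2$. If $h\in L^s_\loc$ with $2<s<4$, the $L^p$ theory \cite{HR72} gives $h\in W^{1,s/2}_\loc\subset L^{2s/(4-s)}_\loc$. After finitely many steps, $h\in W^{1,s}_\loc$ for all $s<\infty$. Schauder estimates for the equation $\dv(\nabla w/v)=h/v$ give $w\in C^{2,\vartheta}_\loc$. The equation for $h$ now has Lipschitz coefficients and a right-hand side in $L^2_\loc$, so $h\in W^{2,2}_\loc$. Differentiating the equation for $w$ twice gives $w\in W^{4,2}_\loc$. If $F=0$, Schauder estimates can be iterated.
\end{proof}

\subsection{Estimates at the unit scale}
Here $\e=1$. Recall that $W^{4,2}$ embeds in $C^{2,1/2}$ in dimension three.

\begin{lemma}\label{lem:unit}
If $u\in W^{4,2}_\loc(B_2)$ and $(\En_1+\Wi_1+\Di_1)(u,B_2)\le K$, then $\|u\|_{W^{4,2}(B_1)}\le C(K)$.
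\end{lemma}

\begin{proof}
The function $u$ is bounded in $W^{1,2}\subset L^6$, so $\Delta u=W'(u)-f$ is bounded in $L^2$. On successively smaller balls we obtain bounds for $u$ in $W^{2,2}\subset L^\infty$, for $f$ in $W^{2,2}$ from $\Delta f=W''(u)f-g$, and for $u$ in $W^{4,2}$.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $t\ge3$ and $u\in W^{4,2}(B_t)$, with $\|u\|_{C^2(B_t)}\le K$ and $\pm u\ge9/10$ in $B_t$. Then
\[
\|u\mp1\|^2_{W^{4,2}(B_1)}\le C(K)\Big(t^3e^{-t}+\int_{B_t}e^{-|x|}g^2\,dx\Big).
\]
\end{lemma}

\begin{proof}
Suppose that $-\Delta\phi+a\phi=F$ in $B_t$ with $a\ge1$. The weight $\eta=e^{-|x|/2}-e^{-t/2}$ satisfies $|\nabla\eta|^2\le\frac12(\eta^2+e^{-t})$. Testing with $\eta^2\phi$ gives
\[
\int_{B_t}\eta^2\phi^2\le C\int_{B_t}\eta^2F^2+Ce^{-t}\int_{B_t}\phi^2 .
\]
We apply this first with $(\phi,a,F)=(f,W''(u),g)$ and then with $(\phi,a,F)=(u\mp1,u(u\pm1),f)$. This bounds $f$ and $u\mp1$ in $L^2(B_2)$. Interior estimates for the same two equations conclude the proof.
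\end{proof}

\section{Analysis of flat transition layers}\label{s:layers}

We continue with $\e=1$, and we regard $q(z)$ as a function of $(y,z)$ independent of $y$.

\begin{definition}
Let $\delta>0$ and $r\ge1/\delta$. A function $u\in W^{4,2}_\loc(Z_r)$ is a \emph{$\delta$-layer of radius $r$} if the following hold.
\begin{itemize}
\item[(L1)] $u=\sgn z$ for $|z|\ge r$, and $\int_{Z_r}(f^2+r^4g^2)\le\delta^2$.
\item[(L2)] The set $\{u=0\}$ is the graph of a function $w\colon D_r\to(-r/4,r/4)$, and
\[
\big|\nabla^iu(y,z)-(\nabla^iq)(z-w(y))\big|\le\delta\big(e^{-|z-w(y)|/10}+r^{-1}\big)\qquad\text{for }|z|\le r,\ i=0,1,2 .
\]
\end{itemize}
\end{definition}

Let $u$ be a $\delta$-layer with $\delta$ small, and set $\psi=\partial_zu$ and $m=\|\psi\|_z^2$. By (L2), for every $y\in D_r$,
\begin{gather}
|\nabla w|+|m-\sigma|+\|\psi-q'(\cdot-w)\|_z+\|\nabla'u\|_z+\|\nabla'\psi\|_z+\|f\|_z\le C\delta,\label{eq:small}\\
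\big\|\big(|1-u^2|+|\nabla u|+|\nabla^2u|\big)\mathbf 1_{\{|z-w|\ge\ell\}}\big\|_z\le C\big(e^{-\ell/10}+r^{-1/2}\big)\qquad\text{for all }\ell\ge0 .\label{eq:tails}
\end{gather}
We split a function $\phi$ on each vertical line as $\phi=a(y)\psi+\phi^\perp$, with $\langle\phi^\perp,\psi\rangle_z=0$. In particular we write
\[
f=h\psi+f^\perp,\qquad\nabla'u=b\,\psi+\omega,\qquad\beta=\langle f,\partial_z\psi\rangle_z=\langle f^\perp,\partial_z\psi\rangle_z ,
\]
where $b=b(y)\in\R^2$ and $\langle\omega,\psi\rangle_z=0$. Note that $|b|+\|\omega\|_z+\|f^\perp\|_z\le C\delta$ and $|\beta|\le C\|f^\perp\|_z$. Finally, let
\[
Q(\phi,\phi')=\int\big(\nabla\phi\cdot\nabla\phi'+W''(u)\phi\phi'\big),\qquad Q(\phi)=Q(\phi,\phi).
\]

\subsection{Uniform estimates}

\begin{lemma}\label{lem:coercive}
Let $\delta$ be small. Let $\phi=a\psi+\phi^\perp\in W^{1,2}\cap L^\infty$ have compact support in $D_r\times[-r,r]$. Then
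\[
c\,\big(\|\nabla a\|_{L^2}^2+\|\phi^\perp\|_{W^{1,2}}^2\big)\le Q(\phi)+C\int_{D_r}a^2\big(h^2+\|f^\perp\|_z\big)\,dy .
\]
\end{lemma}

\begin{proof}
The operator $-\partial_z^2+W''(q)$ on $\R$ is nonnegative, its kernel is spanned by $q'$, and $0$ is isolated in its spectrum. By (L2) and \eqref{eq:small}, on each vertical line the form of $-\partial_z^2+W''(u)$ is therefore coercive on the orthogonal complement of $\psi$. Hence $Q(\phi^\perp)\ge c\|\phi^\perp\|^2_{W^{1,2}}$.

Next we use $L\psi=\partial_zf$ and integrate by parts in $z$:
\begin{align*}
Q(a\psi)&=Q(\psi,a^2\psi)+\int\psi^2|\nabla a|^2=\int_{D_r}\big(m|\nabla a|^2-a^2\beta\big),\\
Q(a\psi,\phi^\perp)&=Q(\psi,a\phi^\perp)+\int\nabla a\cdot(\psi\nabla'\phi^\perp-\phi^\perp\nabla'\psi)=-\int af\,\partial_z\phi^\perp-2\int\phi^\perp\,\nabla a\cdot\nabla'\psi .
\end{align*}
In the last equality we also differentiated $\langle\phi^\perp,\psi\rangle_z=0$ in $y$. The last integral is at most $C\delta\|\nabla a\|_{L^2}\|\phi^\perp\|_{L^2}$. We conclude by Young's inequality, since $\|f\|_z^2=mh^2+\|f^\perp\|_z^2\le C(h^2+\|f^\perp\|_z)$.
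\end{proof}

\begin{lemma}\label{lem:f}
If $\delta$ is small, then $\|h\|_{L^2(D_r)}\le C\delta$ and
\[
\|\nabla h\|_{L^2(D_{3r/4})}+\|h^2\|_{L^2(D_{3r/4})}+\|f^\perp\|_{W^{1,2}(Z_{3r/4})}\le C\delta/r .
\]
\end{lemma}

\begin{proof}
The first bound follows from (L1). Let $\eta\in C_c^\infty(D_r)$ be a cutoff function equal to $1$ on $D_{3r/4}$, with $|\nabla\eta|\le C/r$. By (L1),
\[
Q(\eta f)=\int\eta^2fg+\int|\nabla\eta|^2f^2\le C\delta^2r^{-2}.
\]
Lemma~\ref{lem:coercive} and Young's inequality give
\[
\|\nabla(\eta h)\|_{L^2}^2+\|\eta f^\perp\|_{W^{1,2}}^2\le C\|\eta h^2\|_{L^2}^2+C\delta^2r^{-2}.
\]
Since $\nabla(\eta h^2)=2h\nabla(\eta h)-h^2\nabla\eta$, the Sobolev inequality in the plane yields
\[
\|\eta h^2\|_{L^2}\le C\|\nabla(\eta h^2)\|_{L^1}\le C\delta\|\nabla(\eta h)\|_{L^2}+C\delta^2r^{-1}.
\]
For small $\delta$ the first term on the right can be absorbed.
\end{proof}

From now on $\delta$ is a fixed universal constant for which these two lemmas hold, and we speak simply of \emph{layers}.

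\begin{lemma}\label{lem:b}
There is a universal $\vartheta\in(0,1/2)$ such that, for $y_0\in \overline D_{r/2}$ and $1\le s\le r/8$,
\[
P(s):=\int_{D_s(y_0)}\big(|\nabla b|^2+\|\omega\|_z^2+\|\nabla\omega\|_z^2\big)\,dy\le C(s/r)^{2\vartheta}.
\]
\end{lemma}

\begin{proof}
Let $\bar b$ be the average of $b$ on $D_{2s}(y_0)\setminus D_s(y_0)$. For $i=1,2$ set
\[
X_i=\partial_i-\bar b_i\partial_z,\qquad\phi_i=X_iu=(b_i-\bar b_i)\psi+\omega_i .
\]
Then $\|\phi_i\|_z\le C$, and by \eqref{eq:key}
\[
L\phi_i=X_if=\psi\,\partial_ih+h\,\partial_z\phi_i+X_if^\perp .
\]
Since $\langle\phi_i,\partial_z\phi_i\rangle_z=0$, we obtain $|\langle\phi_i,L\phi_i\rangle_z|\le C(|\nabla h|+\|\nabla f^\perp\|_z)$.

Let $\eta\in C_c^\infty(D_{2s}(y_0))$ be a cutoff function equal to $1$ on $D_s(y_0)$, with $|\nabla\eta|\le C/s$. We apply Lemma~\ref{lem:coercive} to $\eta\phi_i$, and use $Q(\eta\phi_i)=\int\eta^2\phi_iL\phi_i+\int|\nabla\eta|^2\phi_i^2$. This gives
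\[
P(s)\le\frac C{s^2}\int_{D_{2s}(y_0)\setminus D_s(y_0)}\big(|b-\bar b|^2+\|\omega\|_z^2\big)+C\int_{D_{2s}(y_0)}\big(|\nabla h|+h^2+\|f^\perp\|_z+\|\nabla f^\perp\|_z\big).
\]
By Lemma~\ref{lem:f} and the Cauchy--Schwarz inequality, the second term is at most $Cs/r$. The first term is bounded by a constant, so $P(r/8)\le C$. By the Poincar\'e inequality and $s\ge1$, it is also bounded by $C(P(2s)-P(s))$. Thus $P(s)\le\lambda P(2s)+Cs/r$ for a universal $\lambda<1$, and the claim follows by iteration.
\end{proof}

\subsection{The limit of a sequence of layers}

\begin{proposition}\label{prop:limit}
Let $u_k$ be layers of radii $r_k\to\infty$. Set $\e=1/r_k$ and $u_\e(x)=u_k(r_kx)$. Along a subsequence, the zero sets of $u_\e$ over $D_{1/2}$ converge in $C^1$ to the graph $M$ of a function $w\in W^{4,2}_\loc(D_{1/2})$, with $\|w\|_{W^{4,2}(D_{1/4})}\le C$. Moreover, in $Z_{1/2}$ we have $u_\e\to\sgn(z-w(y))$ in $L^1_{\loc}$ and
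\begin{equation}\label{eq:limits}
\begin{aligned}
\mu_\e&\wto\Ha\llcorner M,&\qquad\alpha_\e&\wto\sigma H^2\,\Ha\llcorner M,\\
\e^{-1}\sqrt{2W(u_\e)}\,g_\e\,dx&\wto-\sigma V\,\Ha\llcorner M,&J^\e_{e_3}\,dx&\wto\sigma\,\mathbf j_{e_3}\,\Ha\llcorner M .
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Quantities attached to $u_k$ carry the index $k$, and $\xi=y/r_k$ is the macroscopic variable. We pass to subsequences without further notice.

\step{1}{Convergence of the profiles}
Let $\bar b_k(y)$ be the average of $b_k$ on $D_1(y)$. By Lemma~\ref{lem:b} and the Poincar\'e inequality on dyadic discs,
\[
|\bar b_k(y)-\bar b_k(y')|\le C\Big(\frac{1+|y-y'|}{r_k}\Big)^{\vartheta}\qquad\text{for }y,y'\in \overline D_{r_k/2}.
\]
Hence $\bar b_k(r_k\,\cdot)$ converges uniformly on $\overline D_{1/2}$ to a field $b$ with $\|b\|_{C^{0,\vartheta}}\le C$. Also, $r_k^{-1}w_k(r_k\,\cdot)$ converges uniformly to a Lipschitz function $w$.

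Take $\xi_k\to\xi$ in $\overline D_{1/2}$, put $y_k=r_k\xi_k$, and translate $(y_k,w_k(y_k))$ to the origin. By Lemma~\ref{lem:unit}, the translates of $u_k$ converge in $C^2_\loc$ to a function $u_\infty$. For fixed $s$, Lemma~\ref{lem:f} gives $\int_{D_s(y_k)}\|f_k\|_z^2\le Cs/r_k$, so $\Delta u_\infty=W'(u_\infty)$. Lemma~\ref{lem:b} gives $\nabla'u_\infty=b(\xi)\,\partial_zu_\infty$. By (L2), $u_\infty(0)=0$ and $u_\infty(0,z)\to\pm1$ as $z\to\pm\infty$. Therefore
\[
u_\infty(y,z)=q\Big(\frac{z+b(\xi)\cdot y}{\sqrt{1+|b(\xi)|^2}}\Big).
\]
In particular $\nabla w_k(y_k)\to-b(\xi)$. Since $\xi_k$ was arbitrary, the graphs converge in $C^1$ and $b=-\nabla w$. Using \eqref{eq:tails} to control the tails, we also obtain, uniformly in $\xi$ and with the left-hand sides evaluated at $y=r_k\xi$,
\begin{equation}\label{eq:unif}
b_k\to-\nabla w,\qquad m_k\to\frac\sigma v,\qquad\big\|\sqrt{2W(u_k)}-v\psi_k\big\|_z\to0,\qquad\int_\R\Big(\frac{|\nabla u_k|^2}2+W(u_k)\Big)dz\to\sigma v .
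\end{equation}
This proves the convergence of $u_\e$ and of $\mu_\e$. By Lemma~\ref{lem:b}, $w\in W^{2,2}(D_{1/2})$ with a universal bound.

\step{2}{Convergence of the curvature}
Let $\gamma_k=\langle g_k,\psi_k\rangle_z$. By Lemma~\ref{lem:f} and (L1), on $D_{1/2}$ we have
\[
r_kh_k(r_k\,\cdot)\wto h\ \text{ in }W^{1,2},\qquad r_k^2\beta_k(r_k\,\cdot)\wto\beta\ \text{ in }L^2,\qquad r_k^3\gamma_k(r_k\,\cdot)\wto\gamma\ \text{ in }L^2,
\]
with universal bounds. The first convergence is strong in $L^4$. For any layer,
\[
mh=\langle f,\psi\rangle_z=-\langle\Delta_yu,\psi\rangle_z=-\dv\langle\nabla'u,\psi\rangle_z=-\dv(mb),
\]
because the omitted terms are derivatives in $z$. In the limit, \eqref{eq:unif} gives $h=vH$. Since $\|f_k\|_z^2=m_kh_k^2+\|f_k^\perp\|_z^2$ and $f_k^\perp\to0$ in $L^2(Z_{r_k/2})$, the convergence of $\alpha_\e$ follows, again using \eqref{eq:tails}.

\step{3}{Convergence of the flux}
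For any layer,
\[
J_{e_3}=\psi^2\nabla h+\psi\nabla f^\perp-f^\perp\nabla\psi-\tfrac12f^2e_3 .
\]
By Lemma~\ref{lem:f}, (L1) and \eqref{eq:tails},
\begin{equation}\label{eq:conc}
\int_{Z_{r/2}\cap\{|z-w|\ge\ell\}}\big(|J_{e_3}|+r|g\psi|\big)\le C\big(e^{-\ell/10}+r^{-1/2}\big)\qquad\text{for all }\ell\ge0.
\end{equation}
Hence the measures $J^\e_{e_3}dx$ and $g_\e\partial_zu_\e\,dx$ are bounded in $Z_{1/2}$ and concentrate on $M$. To find their limits it suffices to integrate in $z$. Using $\nabla'\psi=b\,\partial_z\psi+\partial_z\omega$, we get
\[
\int_\R J_{e_3}\,dz=\Big(m\nabla h-2\beta b-2\langle f^\perp,\partial_z\omega\rangle_z,\ \ -2\beta-\tfrac12mh^2-\tfrac12\|f^\perp\|_z^2\Big).
\]
By Lemmas~\ref{lem:f} and~\ref{lem:b}, the last term of each component is $O(1/r)$ in $L^1(D_{r/2})$. It follows that $J^\e_{e_3}dx$ and $g_\e\partial_zu_\e\,dx$ converge to the images, under $\xi\mapsto(\xi,w(\xi))$, of $(\mathcal J',\mathcal J_3)\,d\xi$ and $\gamma\,d\xi$, where
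\[
\mathcal J'=\frac\sigma v\nabla h+2\beta\nabla w,\qquad\mathcal J_3=-2\beta-\frac{\sigma h^2}{2v}.
\]

\step{4}{Identification of the limit}
Passing to the limit in \eqref{eq:J}, we find
\[
\int_{D_{1/2}}(\mathcal J',\mathcal J_3)\cdot\nabla\Phi(\xi,w(\xi))\,d\xi=\int_{D_{1/2}}\gamma\,\Phi(\xi,w(\xi))\,d\xi\qquad\text{for all }\Phi\in C^1_c(Z_{1/2}).
\]
First take $\Phi=\varphi(\xi)(z-w(\xi))$ near $M$, which is admissible because $w\in C^1$. This gives $\mathcal J_3=\mathcal J'\cdot\nabla w$, that is,
\[
2\beta=-\frac\sigma{v^3}\Big(\nabla h\cdot\nabla w+\frac{h^2}2\Big).
\]
Hence $\mathcal J'=\sigma j$, with $j$ as in \eqref{eq:j}. Next take $\Phi=\varphi(\xi)$ near $M$. This gives $\sigma\dv j=-\gamma$. By Lemma~\ref{lem:boot}, $w$ has the stated regularity and $\gamma=-\sigma V$.

Since $d\Ha=v\,d\xi$, we have proved the last convergence in \eqref{eq:limits}. Finally, by \eqref{eq:unif} and (L1),
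\[
r_k\int_{Z_{r_k/2}}|g_k|\,\big|\sqrt{2W(u_k)}-v\psi_k\big|\to0 .
\]
So $\e^{-1}\sqrt{2W(u_\e)}\,g_\e\,dx$ converges to the image of $v\gamma\,d\xi$, which is $-\sigma V\,\Ha\llcorner M$.
\end{proof}

\section{On the flatness of the zero level set}\label{s:flat}

In this section we show that a phase field with area ratio close to one and with small curvature and slope is a layer, at a scale comparable to that of its domain.

\begin{theorem}\label{thm:flat}
There are universal constants $\theta,\delta_0\in(0,1)$ with the following property. Let $R\ge1/\delta_0$ and let $u\in W^{4,2}_\loc(B_R)$ satisfy
\[
\Theta_u(0,R)\le1+\tau_0,\qquad\int_{B_R}(f^2+R^4g^2)\le\delta_0 .
\]
Then, with $r=\theta R$, the following hold for every $x\in B_r$.
\begin{itemize}
\item[(i)] $\|u\|_{W^{4,2}(B_1(x))}\le C$, and if $|u(x)|\le9/10$ then $u$ has a zero in $B_3(x)$.
\item[(ii)] If $u(x)=0$, then $\nabla u(x)\neq0$. If moreover $e$ is a unit vector with $|e-\nu(x)|\le\delta_0$, then in coordinates centred at $x$ with $e_3=e$, the function $u$ coincides on $D_r\times(-r/2,r/2)$ with a layer of radius $r$.
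\end{itemize}
\end{theorem}

We first propagate the bound on the area ratio down to the unit scale.

\begin{lemma}\label{lem:density}
There is a universal $\delta_1\in(0,1/2)$ such that, if $u\in C^2(B_R)$, $\Theta_u(0,R)\le1+\tau_0$ and $\int_{B_R}f^2\le\delta_1$, then $\Theta_u(x,s)\le1+\tau_0$ for all $x\in B_{\theta_0R}$ and $1/\delta_1\le s\le\theta_0R$.
\end{lemma}

\begin{proof}
Consider first $s\in[\theta_0^2R,\theta_0R]$. If no $\delta_1$ works, there are counterexamples with $R_k\to\infty$ and $\int f_k^2\to0$. We rescale them to $B_1$. By Theorem~\ref{thm:RS}, their energy measures subconverge to a stationary integral varifold of mass at most $(1+\tau_0)\pi$. This varifold has area ratio at least $1+\tau_0$ in a closed ball with centre in $\overline B_{\theta_0}$ and radius in $[\theta_0^2,\theta_0]$, contrary to (A1). Smaller values of $s$ are reached by applying this case successively to the balls $B_{\theta_0^iR}(x)$, $i\ge1$.
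\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
By Lemmas~\ref{lem:density} and~\ref{lem:unit}, if $\delta_0$ is small then $\|u\|_{W^{4,2}(B_1(x))}\le C$ for all $x\in B_{\theta_0R}$. Suppose that one of the other assertions fails for $\theta=1/k$ and $\delta_0=1/k^2$, for all large $k$. Let $u_k$ and $R_k\ge k^2$ be the counterexamples. We set $B^k=B_{\theta_0R_k/2}$ and $\Sigma_k=\{u_k=0\}$.

\step{1}{The unit scale}
Let $x_k\in B^k$. A subsequence of $u_k(x_k+\cdot)$ converges in $C^2_\loc$ to a bounded entire solution of $\Delta u=W'(u)$. By Lemma~\ref{lem:density} and (A3), the limit is $\pm1$ or a planar profile. Since $q^{-1}(9/10)<3$, for large $k$ every point of $B^k$ where $|u_k|\le9/10$ is at distance less than $3$ from $\Sigma_k$. Moreover $\nabla u_k\ne0$ on $\Sigma_k\cap B^k$, and for every fixed $\ell$
\begin{equation}\label{eq:planar}
\sup_{x\in\Sigma_k\cap B^k}\big\|u_k-q\big(\nu_k(x)\cdot(\,\cdot-x)\big)\big\|_{C^2(B_\ell(x))}\to0 .
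\end{equation}

\step{2}{A criterion for being a layer}
We claim that there is a universal $\kappa\in(0,1/100)$ with the following property. Let $x_k\in\Sigma_k$ and $r_k\to\infty$ be such that $B_{4r_k}(x_k)\subset B^k$. Suppose that $|\nu_k-e_k|\le2\kappa$ on $\Sigma_k\cap B_{4r_k}(x_k)$ for some unit vectors $e_k$. Then, for large $k$, the conclusion of (ii) holds at $x_k$ with direction $e_k$ and radius $r_k$.

We choose the coordinates accordingly and drop the index $k$. Since $\partial_zu>0$ on $\Sigma\cap B_{4r}$, each vertical chord of $B_{4r}$ contains at most one zero. The sheet of $\Sigma$ through the origin has slope at most $3\kappa$, so it continues to a graph $z=w(y)$ over $D_{3r}$. This graph is all of $\Sigma\cap(D_{3r}\times(-2r,2r))$.

Let $x=(y,z)\in D_r\times[-r,r]$ with $\ell=|z-w(y)|\ge10$. The distance from $x$ to $\Sigma$ exceeds $\ell/2+3$. By Step 1, $|u|>9/10$ in $B_{\ell/2}(x)$. Lemma~\ref{lem:tail} gives
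\begin{equation}\label{eq:far}
\|u-\sgn(z-w(y))\|^2_{W^{4,2}(B_1(x))}\le Ce^{-2\ell/5}+C\int_{B_{4r}}e^{-|x'-x|}g(x')^2\,dx' .
\end{equation}
Fix a cutoff function $\zeta\in C_c^\infty((-1,1))$ equal to $1$ on $[-1/2,1/2]$, and define on $Z_r$
\[
\tilde u=\zeta(z/r)\,u+(1-\zeta(z/r))\sgn z .
\]
We integrate \eqref{eq:far} over $x\in T=D_r\times\{r/2\le|z|\le r\}$. Since $\int_{B_{4r}}g^2=o(r^{-4})$, we obtain $\|\tilde u-\sgn z\|^2_{W^{4,2}(T)}=o(r^{-4})$. Hence $\tilde u$ satisfies (L1) for large $k$.

By \eqref{eq:far} and the Sobolev embedding, the left-hand side of the inequality in (L2) is at most $Ce^{-\ell/5}+o(r^{-2})$ for $\ell\ge10$. So (L2) holds for $\ell\ge\ell_0$, where $\ell_0$ is universal. For $\ell\le\ell_0$ we apply \eqref{eq:planar} at $(y,w(y))$, and find that the left-hand side is at most $C\ell_0\kappa+o(1)$. Choosing $\kappa$ small proves the claim.

\step{3}{The oscillation of the normal}
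For $x\in\Sigma_k\cap B^k$ let $d_k(x)$ be the distance from $x$ to $\partial B^k$, and set
\[
\rho_k(x)=\sup\big\{\rho\le d_k(x):\ |\nu_k-\nu_k(x)|\le\kappa\text{ on }\Sigma_k\cap B_\rho(x)\big\},\qquad\Lambda_k=\sup_{\Sigma_k\cap B^k}\frac{d_k}{\rho_k}.
\]
By \eqref{eq:planar}, $\Lambda_k$ is finite for large $k$. We claim that it stays bounded.

Suppose that $\Lambda_k\to\infty$ along a subsequence. Choose $x_k$ with $d_k(x_k)/\rho_k(x_k)\ge\Lambda_k/2$, and put $s_k=\rho_k(x_k)$. Then $d_k(x_k)/s_k\to\infty$, and $s_k\to\infty$ by \eqref{eq:planar}. For $x\in\Sigma_k$ with $|x-x_k|\le d_k(x_k)/2$ we have
\begin{equation}\label{eq:pick}
\rho_k(x)\ge d_k(x)/\Lambda_k\ge s_k/4 .
\end{equation}
We translate $x_k$ to the origin and rescale by $1/s_k$. By Lemma~\ref{lem:density}, Theorem~\ref{thm:RS} and (A2), the energy measures subconverge to zero or to a plane $\Pi$.

By \eqref{eq:pick} and Step 2, around any bounded sequence of rescaled zeros we have layers, of rescaled radius $1/16$. By Proposition~\ref{prop:limit}, near these points the zero sets subconverge in $C^1$ to graphs contained in the support of the limit measure. Thus the limit is a plane $\Pi$. The local Hausdorff limit of the zero sets is nonempty, closed and relatively open in $\Pi$, so it equals $\Pi$. Moreover, on bounded sets the normals $\nu_k$ are uniformly close to one of the two unit normals of $\Pi$.

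For large $k$, any two rescaled zeros in $B_2$ can be joined by a chain of zeros in $B_3$ with steps shorter than $1/4$. By \eqref{eq:pick}, the normal changes by at most $\kappa$ at each step, so it stays close to the same normal of $\Pi$. Hence the oscillation of $\nu_k$ on $\Sigma_k\cap B_{2s_k}(x_k)$ tends to zero. This contradicts $\rho_k(x_k)=s_k$.

\step{4}{Conclusion}
By Step 3, $\rho_k\ge cR_k$ on $\Sigma_k\cap B_{R_k/k}$, with $c>0$ independent of $k$. For large $k$, Step 2 therefore applies with $r_k=R_k/k$, at every point of this set and for every direction within $1/k^2$ of the normal. Together with Step 1, this shows that $u_k$ is not a counterexample.
\end{proof}

We restate the result in the original variables.

\begin{corollary}\label{cor:local}
In the setting of Theorem~\ref{thm:static}, let $\overline B_\rho(x)\subset\Omega$ satisfy
\begin{equation}\label{eq:good}
\mu(\overline B_\rho(x))<(1+\tau_0)\pi\rho^2,\qquad\alpha(\overline B_\rho(x))+\rho^4\sup_\e\Di_\e(u_\e,\Omega)<\delta_0 .
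\end{equation}
\begin{itemize}
\item[(a)] If $x\notin\spt\mu$, then in a neighbourhood of $x$ the function $\chi_E$ is constant, $u_\e$ has no zeros for small $\e$, and $\alpha_\e\to0$ and $J^\e_e\to0$ in $L^1$.
\item[(b)] If $x\in\spt\mu$, then after a rigid motion taking $x$ to $0$ and a dilation by $(\theta\rho)^{-1}$, the set $\spt\mu$ coincides in $D_{1/2}\times(-1/2,1/2)$ with the graph of a function $w$ such that $\|w\|_{W^{4,2}(D_{1/4})}\le C$, and $E$ lies above it. Near $x$, the zero sets converge to this graph in $C^1$, and \eqref{eq:limits} holds, with $e_3$ replaced by any $e\in\R^3$.
\end{itemize}
\end{corollary}

\begin{proof}
By \eqref{eq:scaling}, Theorem~\ref{thm:flat} applies with $R=\rho/\e$ for small $\e$.

Suppose that, along a subsequence, a fixed ball around $x$ contains no zeros. Then $|u_\e|>9/10$ in a smaller ball by Theorem~\ref{thm:flat}(i). Integrating the estimate of Lemma~\ref{lem:tail}, we see that the blown-up function is $O(\e^2)$-close to $\pm1$ in $W^{4,2}$ on a ball of radius comparable to $1/\e$. So $x\notin\spt\mu$, and (a) holds along the subsequence.

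Suppose instead that, along a subsequence, there are zeros $x_\e\to x$, with $\nu(x_\e)\to\nu_0$. Then Theorem~\ref{thm:flat}(ii) and Proposition~\ref{prop:limit} apply in every direction $e$ with $|e-\nu_0|<\delta_0$. So $x\in\spt\mu$, and (b) holds along a further subsequence for these $e$. It then holds for all $e$, since $J_e^\e$ and $\mathbf j_e$ are linear in $e$.

Which case occurs, and all the limits, are determined by $\mu$ and $E$. Hence the whole sequence converges.
\end{proof}

\section{On the regularity of the limit interface}\label{s:static}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
Let $S$ be the finite set of points $x$ with $\alpha(\{x\})\ge\delta_0$. If $x\notin S$ and $\Theta(\mu,x)\le1$, then \eqref{eq:good} holds for small $\rho$.

\step{1}{The density is one on $M$}
Let $x\in M$, say $x=0$. Let $\mathbf C$ be a tangent cone of $\mu$ at $0$, obtained along radii $\rho_i\to0$. Choose $\e_i\ll\rho_i$ by a diagonal argument, and regard $u_{\e_i}(\rho_i\,\cdot)$ as phase fields with parameter $\e_i/\rho_i$. We can arrange that their energy measures converge to $\mathbf C$, their curvature measures converge to a measure supported at the origin, and the functions converge to some $\chi_F$. Their slopes tend to zero. By Corollary~\ref{cor:local}, away from the origin $\chi_F$ is locally constant outside $\spt\mathbf C$, and it changes sign across $\spt\mathbf C$ at points of density one.

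The link of $\mathbf C$ is a finite stationary net of geodesic arcs in the sphere \cite{AA76}. All densities of $\mathbf C$ are at most $\Theta(\mu,0)<2$. Hence the arcs have multiplicity one, and at most three of them meet at a vertex. Three is impossible, because $\chi_F$ changes sign across each arc. So the link is a disjoint union of great circles, and therefore a single great circle. Thus every tangent cone at a point of $M$ is a plane of multiplicity one. (See \cite{RuS25} for a related analysis of varifolds.)

\step{2}{Convergence away from $S$}
By Step 1 and Corollary~\ref{cor:local}, assertions (i) and (ii) and the convergence in (iii) hold in $U\setminus S$. For $\varphi\in C_c(\Omega)$,
\[
\int|\varphi|\,\e^{-1}\sqrt{2W(u_\e)}\,|g_\e|\le\Di_\e(u_\e,\Omega)^{1/2}\Big(\int\varphi^2\,\frac{2W(u_\e)}\e\Big)^{1/2},
\]
and the last integral tends to $\sigma\int\varphi^2d\mu$ by Theorem~\ref{thm:RS}. By duality we obtain the inequality in (iii), so that $V\in L^2(M\setminus S)$. Since $\mu(S)=0$, the same estimate shows that the measures in (iii) do not concentrate on $S$, so they converge in all of $U$. In the same way, the measures $g_\e\partial_eu_\e\,dx$ do not concentrate on $S$.

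It remains to prove that $M$ is a $W^{4,2}$ surface near each point of $S\cap M$. Let $0$ be such a point. We work in a small ball $B$ around it which contains no other point of $S$.

\step{3}{Estimates on annuli}
If $x\in M\setminus\{0\}$ is close to $0$, then $B_{|x|/2}(x)$ satisfies \eqref{eq:good}. Indeed, the tangent cones at $0$ are planes of multiplicity one, and $\alpha(B_\rho\setminus\{0\})\to0$ as $\rho\to0$. By Corollary~\ref{cor:local}(b), any sequence of blow-ups of $M$ at $0$ subconverges to a plane in $C^2_\loc(\R^3\setminus\{0\})$, with a single sheet. In particular $|A|\le C/|x|$. Set
\[
A_k=M\cap\big(B_{10^{-k}}\setminus B_{10^{-k-1}}\big),\qquad I_k=\int_{A_k}H^2\,d\Ha,
\]
so that $I_k\to0$. We regard \eqref{eq:V} as a linear equation for $H$, with potential $|A|^2-H^2/2$ and right-hand side $V\in L^2$. Interior estimates give, for large $k$,
\begin{equation}\label{eq:annulus}
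\sup_{A_k}|x||H|+\big\||x|\nabla_MH\big\|_{L^2(A_k)}\le C\big(I_{k-1}+I_k+I_{k+1}\big)^{1/2}+C\,10^{-2k}.
\end{equation}
In the rest of the proof, constants may depend on $M$.

\step{4}{The residues vanish}
Let $K$ be a Killing field and let $\eta\in C^1_c(B)$ be constant near $0$. By \eqref{eq:jK}, there is a number $\mathrm{Res}(K)$, linear in $K$ and independent of $\eta$, such that
\begin{equation}\label{eq:res}
\int_M\mathbf j_K\cdot\nabla\eta\,d\Ha+\int_M\eta\,(K\cdot N)V\,d\Ha=\eta(0)\,\mathrm{Res}(K).
\end{equation}
We claim that $\mathrm{Res}(K)=0$.

Let $K=e$ be constant. By \eqref{eq:J}, which holds in the whole ball, $\int J^\e_e\cdot\nabla\eta=\int\eta\,g_\e\partial_eu_\e$. The left-hand side tends to $\sigma\int_M\mathbf j_e\cdot\nabla\eta$ by Corollary~\ref{cor:local}. Away from $0$, the same corollary and \eqref{eq:jK} give $g_\e\partial_eu_\e\,dx\wto-\sigma(e\cdot N)V\,\Ha\llcorner M$. By Step 2 this convergence holds across $0$ as well. Hence $\mathrm{Res}(e)=0$.

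If $K$ is a rotation about $0$, then $|\mathbf j_K|\le C(|x||\nabla_MH|+|H|+|x|H^2)$. We take in \eqref{eq:res} a cutoff function equal to $1$ on $B_{10^{-k-1}}$ and supported in $B_{10^{-k}}$, with gradient at most $C10^k$. By \eqref{eq:annulus}, the left-hand side tends to zero as $k\to\infty$. The claim follows.

\step{5}{Decay of the energy}
We claim that, for all large $k$,
\begin{equation}\label{eq:three}
I_k\le\tfrac14(I_{k-1}+I_{k+1})+10^{-k}.
\end{equation}
Suppose that this fails for infinitely many $k$. Along a subsequence, $M_k=10^kM$ converges to a plane, which we take to be $\{z=0\}$ with $N\to e_3$. The $L^2$ norm of $V$ on $M_k\cap B_{10}$ is $O(10^{-2k})=o(I_k^{1/2})$. By interior estimates, the functions $I_k^{-1/2}H_{M_k}$ converge in $W^{1,2}_\loc$ to a harmonic function $\mathfrak h$ on $\{10^{-2}<|\xi|<10\}$. Denote by $\|\cdot\|_{\rm in}$, $\|\cdot\|_{\rm mid}$, $\|\cdot\|_{\rm out}$ the $L^2$ norms on the three annuli into which the radii $10^{-1}$ and $1$ divide this set. Then
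\[
\|\mathfrak h\|_{\rm mid}=1,\qquad\|\mathfrak h\|_{\rm in}\le2,\qquad\|\mathfrak h\|_{\rm out}\le2 .
\]
We write \eqref{eq:res} on $M_k$ for $K=e_3$ and $K=x_ie_3-ze_i$, $i=1,2$, with a radial $\eta$ equal to $1$ on $B_{1/10}$ and supported in $B_1$. We divide by $I_k^{1/2}$ and let $k\to\infty$. The term quadratic in $H$ disappears because $I_k\to0$, and we obtain
\[
\int(l\,\nabla\mathfrak h-\mathfrak h\,\nabla l)\cdot\nabla\eta\,d\xi=0\qquad\text{for }l=1,\ \xi_1,\ \xi_2 .
\]
Thus the Fourier expansion of $\mathfrak h$ contains neither $\log|\xi|$ nor terms homogeneous of degree $-1$.

Write $\mathfrak h=\mathfrak h_++\mathfrak h_-$, where $\mathfrak h_+$ collects the degrees $\ge0$ and $\mathfrak h_-$ the degrees $\le-2$. By orthogonality and homogeneity, the norm of $\mathfrak h_+$ decreases at least by a factor $10$ from each annulus to the next one inwards. The same is true for $\mathfrak h_-$ outwards. Hence the finite numbers $a_+=\|\mathfrak h_+\|_{\rm out}$ and $a_-=\|\mathfrak h_-\|_{\rm in}$ satisfy $a_\pm\le2+a_\mp/100$, so $a_\pm<3$. Then $1=\|\mathfrak h\|_{\rm mid}\le(a_++a_-)/10<1$, a contradiction.

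For a large constant $C$, \eqref{eq:three} shows that the bounded sequence $F_k=I_k-C2^{-k}$ satisfies $F_k\le\frac14(F_{k-1}+F_{k+1})$ for $k>k_0$, and $F_{k_0}\le0$. Therefore $I_k\le C2^{-k}$ for $k\ge k_0$.

\step{6}{Removal of the singularity}
By Step 5 and \eqref{eq:annulus}, there is $p>2$ such that $H\in L^p$ and $\nabla_MH\in L^{p/2}$ near $0$. Since $\Theta(\mu,0)=1$, Allard's theorem shows that $M$ is the graph of a $C^{1,1-2/p}$ function $w$ near $0$. Elliptic regularity for the mean curvature equation gives $w\in W^{2,p}$, and hence $h=vH\in W^{1,p/2}\cap L^p$.

Since $\mathrm{Res}(e_3)=0$, the equation $\dv j=V$ holds against all test functions that are constant near the origin. These are dense in $W^{1,s}_0$ for every $s<\infty$, and $j\in L^{p/2}$. So the equation holds in the sense of distributions in a full disc. By Lemma~\ref{lem:boot}, $w\in W^{4,2}$ near the origin. The set $E$ lies on one side of the graph, because $\chi_E$ changes sign across $M\setminus\{0\}$.

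Finally, if $\Di_\e(u_\e,\Omega)\to0$, then $V=0$ by (iii), and $M$ is smooth by Lemma~\ref{lem:boot}.
\end{proof}

\section{Proof of the main result}\label{s:main}

For fixed $\e$, equation \eqref{eq:flow} has the form $\partial_tu+\Delta^2u=F(u)$, where $F$ is locally Lipschitz from $-1+W^{2,2}(\R^3)$ to $L^2(\R^3)$. So it has a unique local solution, which is smooth for $t>0$. We write $\En_\e(t)$, $\Wi_\e(t)$, $\Di_\e(t)$ for the three functionals of $u_\e(t)$ on $\R^3$. Then $\Di_\e(t)=\int\e|\partial_tu_\e|^2$ and
\begin{equation}\label{eq:diss}
\Wi_\e(t)+2\int_0^t\Di_\e(s)\,ds=\Wi_\e(0),\qquad\sigma\frac d{dt}\int\varphi\,d\mu_\e=\int(\varphi f_\e-\e\nabla\varphi\cdot\nabla u_\e)\,\partial_tu_\e
\end{equation}
for $\varphi\in W^{1,\infty}(\R^3)$. Taking $\varphi=1$, we get
\begin{equation}\label{eq:area}
\En_\e(t)\le\En_\e(0)+\Wi_\e(0)\sqrt t .
\end{equation}
These estimates control $\|u_\e(t)+1\|_{W^{2,2}}$ on bounded time intervals, so the solution is global. See \cite{CL11} for a related existence result in bounded domains.

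We first state what holds at any energy. The compactness argument is in the spirit of \cite{MR08}.

\begin{theorem}\label{thm:general}
Assume the hypotheses of Theorem~\ref{thm:main}, with $\Lambda<\infty$ in place of $\Lambda<32\pi$. Then every sequence $\e\to0$ has a subsequence along which $u_\e(t)\to\chi_{E_t}$ in $L^1_\loc$ and $\mu_\e(t)\wto\mu_t$ for all $t\ge0$. The sets $E_t$ have finite measure and depend continuously on $t$ in $L^1$. For $t>0$, $\mu_t$ is a finite integral varifold. There is $\mathcal V\in L^2(d\mu_t\,dt)$ such that, for all $t>0$ and $\varphi\in C_c^1(\R^3)$,
\begin{gather}
\int_{E_t}\varphi\,dx-\int_{E_0}\varphi\,dx=\int_0^t\!\!\int\varphi\,\mathcal V\,d\mu_s\,ds,\label{eq:transport}\\
\int|\vec H|^2\,d\mu_t+2\int_0^t\!\!\int\mathcal V^2\,d\mu_s\,ds\le\Lambda.\label{eq:energy}
\end{gather}
For a.e.\ $t$, in the open set $U_t=\{\Theta(\mu_t,\cdot)<2\}$ the boundary of $E_t$ is an embedded $W^{4,2}_\loc$ surface $M_t$, we have $\mu_t=\Ha\llcorner M_t$, and $\mathcal V=\Delta_{M_t}H+|A|^2H-\frac12H^3$ almost everywhere on $M_t$.
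\end{theorem}

\begin{proof}
\step{1}{Compactness}
Let $\Psi(u)=\int_{-1}^u\sqrt{2W}$. By \eqref{eq:diss} and \eqref{eq:area}, on bounded time intervals we have, uniformly in $\e$,
\[
\|\nabla\Psi(u_\e(t))\|_{L^1}\le C,\qquad\|\Psi(u_\e(t))-\Psi(u_\e(s))\|_{L^1}\le C|t-s|^{1/2},
\]
and
\[
\Big|\int\varphi\,d\mu_\e(t)-\int\varphi\,d\mu_\e(s)\Big|\le C\|\varphi\|_{C^1}|t-s|^{1/2}.
\]
In this proof, constants may depend on the data and on the time interval. By the Sobolev inequality, $\Psi(u_\e(t))$ is bounded in $L^{3/2}(\R^3)$. The Arzel\`a--Ascoli theorem gives a subsequence along which $\Psi(u_\e(t))$ converges in $L^1_\loc$ and $\mu_\e(t)\wto\mu_t$ for all $t$. Since $\int W(u_\e(t))\to0$, the first limit is $\sigma\mathbf 1_{E_t}$ for a set $E_t$ of finite measure, and $u_\e(t)\to\chi_{E_t}$. Theorem~\ref{thm:RS} applies at every $t>0$.

\step{2}{The velocity}
Let $\phi\in C_c^1(\R^3\times(0,t))$. By the Cauchy--Schwarz inequality and Theorem~\ref{thm:RS},
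\[
\sigma\Big|\int_0^t\!\!\int_{E_s}\partial_s\phi\Big|=\lim_{\e\to0}\Big|\int_0^t\!\!\int\phi\,\sqrt{2W(u_\e)}\,\partial_su_\e\Big|\le\Big(\sigma\int_0^t\!\!\int\phi^2\,d\mu_s\,ds\Big)^{1/2}\liminf_{\e\to0}\Big(\int_0^t\Di_\e\Big)^{1/2}.
\]
The Riesz representation theorem gives $\mathcal V$ satisfying \eqref{eq:transport} and $\sigma\int_0^t\int\mathcal V^2\,d\mu_s\,ds\le\liminf\int_0^t\Di_\e$. Together with \eqref{eq:diss} and Theorem~\ref{thm:RS}, this proves \eqref{eq:energy}.

\step{3}{The equation}
By Fatou's lemma, $\liminf\Di_\e(t)<\infty$ for a.e.\ $t$. At such a time, Theorem~\ref{thm:static} applies along a subsequence and gives the structure of $\mu_t$ and $E_t$ in $U_t$. The subsequence depends on $t$, but $M_t$ and $V$ do not depend on the subsequence.

We index the sequence of Step 1 by $k$. Fix $T>0$ and $\varphi\in C^1_c(\R^3)$, and set
\[
G_k(t)=\int\varphi\,\partial_t\Psi(u_k)\,dx=-\frac1{\e_k}\int\varphi\sqrt{2W(u_k)}\,g_{\e_k}\,dx,\qquad G(t)=\sigma\int\varphi\,\mathcal V\,d\mu_t .
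\]
Then $|G_k|\le C\Di_k^{1/2}$ and $G_k\wto G$ in $L^2(0,T)$. By Mazur's lemma, there are convex combinations $\sum_{k\ge i}\lambda_{ik}G_k$ which converge to $G$ almost everywhere as $i\to\infty$. By Fatou's lemma,
\[
D_*(t):=\liminf_{i\to\infty}\sum_{k\ge i}\lambda_{ik}\Di_k(t)<\infty\qquad\text{for a.e.\ }t .
\]
Fix a time $t$ at which all this holds and at which $\spt\varphi\subset U_t$. Set $G^*=\sigma\int_{M_t}\varphi V\,d\Ha$. By Theorem~\ref{thm:static}(iii), $G_k(t)\to G^*$ along every subsequence on which $\Di_k(t)$ is bounded. Given $L_0\ge1$, we split the convex combinations according to whether $\Di_k(t)\le L_0$ or not, and obtain
\[
|G(t)-G^*|\le\liminf_{i\to\infty}\sum_{k\ge i,\ \Di_k(t)>L_0}\lambda_{ik}\big(C\Di_k(t)^{1/2}+|G^*|\big)\le\frac{C+|G^*|}{\sqrt{L_0}}\,D_*(t).
\]
Letting $L_0\to\infty$ gives $G(t)=G^*$. We now let $\varphi$ range over a countable family which contains a dense subset of $C_c(O)$ for every open set $O$. It follows that $\mathcal V=V$ almost everywhere on $M_t$, for a.e.\ $t$.
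\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Theorem~\ref{thm:general}. For $t>0$, the support of $\mu_t$ is compact. By \eqref{eq:LY} and \eqref{eq:energy},
\[
\Theta(\mu_t,\cdot)\le\frac{\Lambda}{16\pi}<2,
\]
so $U_t=\R^3$. Hence, for a.e.\ $t$, $\Sigma_t=M_t$ is a compact embedded surface without boundary, or is empty. It is the boundary of $E_t$, which has finite measure and is therefore bounded. This proves (i). Assertions (ii) and (iii) are \eqref{eq:transport} and \eqref{eq:energy} with $\mathcal V=V$.
\end{proof}

\begin{corollary}\label{cor:long}
In Theorem~\ref{thm:main}, suppose that $\Sigma_t\neq\emptyset$ for a.e.\ $t$. Then there are times $t_i\to\infty$ such that the surfaces $\Sigma_{t_i}$, suitably translated and rescaled to unit area, converge as measures to a smooth closed embedded Willmore surface.
\end{corollary}

\begin{proof}
The function $D(t)=\liminf_\e\Di_\e(t)$ is integrable on $(0,\infty)$. So there are times $t_i\to\infty$, at which (i) and (iii) hold and $\Sigma_{t_i}\neq\emptyset$, such that $t_iD(t_i)\to0$. Let $\lambda_i^2=\Ha(\Sigma_{t_i})$. By \eqref{eq:area}, $\lambda_i^4\le C(1+t_i)$, and hence $\lambda_i^4D(t_i)\to0$.

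Each $\Sigma_{t_i}$ is connected, because every component has energy at least $16\pi$. Its diameter is at most $C\lambda_i$ by \cite[Lemma 1.1]{Sim93}. So, after translation and rescaling, the area measures subconverge to a probability measure $\mu$ with compact support. By a diagonal argument and \eqref{eq:scaling}, $\mu$ is the limit of the energy measures of phase fields whose slopes tend to zero and whose Willmore energies are at most $\sigma\Lambda+o(1)$. By \eqref{eq:LY}, its density is less than two everywhere. We conclude by applying Theorem~\ref{thm:static} in a large ball.
\end{proof}

\end{document}
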